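\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{headtheorem}{Theorem}
\renewcommand{\theheadtheorem}{\Alph{headtheorem}}
\newtheorem{headexample}{Example}
\renewcommand{\theheadexample}{\Alph{headexample}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{para}[theorem]{}
\newtheorem{question}[theorem]{Question}
\newtheorem{setup}[theorem]{Setup}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Image}{Image}
\DeclareMathOperator{\Ker}{Ker}
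\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Tor}{Tor}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\LK}{\mathcal{L}_K}
\newcommand{\EK}{\mathcal{E}_K}
\newcommand{\lm}{{\triangleleft}}
\newcommand{\rmk}{{\triangleright}}

\title{The regularity functions of Tor and Ext}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which functions occur as the Castelnuovo--Mumford regularity of the even (or odd) Tor modules over a graded complete intersection. Up to a linear term, they are exactly the functions computable in logarithmic space with the help of matrix ranks over the ground field. All of them occur in codimension two, over every field. Over arbitrary standard graded algebras the same holds for both Tor and Ext, with linear space in place of logarithmic space, and Koszul algebras of dimension two suffice. In particular, over a complete intersection the regularity of $\Tor_n$ can be the $n$th prime number, and its eventual linearity is undecidable.
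\end{abstract}

\maketitle

\section{Introduction}

For a homogeneous ideal $I$ in a polynomial ring over a field $K$, the function $\reg(I^n)$ is eventually linear, by theorems of Cutkosky, Herzog and Trung \cite{CHT99} and Kodiyalam \cite{Kod00}. The problem of describing the whole function is studied in \cite{HNT23}. For other families of ideals linearity can fail. Recently H\`a and T.~N.~Trung \cite{HT26} proved that the regularity of symbolic powers can grow quadratically, and they confirmed the quadratic growth of a sum of two powers conjectured in \cite{HNN25}.

A parallel problem arises when the homological degree replaces the exponent. Let $M$ and $N$ be finitely generated graded modules over a graded complete intersection $A$, and let $\ell\in\{0,1\}$. Ghosh and Puthenpurakal \cite{GP19} asked whether $\Ext_A^{2i+\ell}(M,N)$ and $\Tor^A_{2i+\ell}(M,N)$ have regularity linear in $i$ for $i\gg0$. Chardin, Ghosh and Nemati \cite{CGN22} obtained the following answers.
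\begin{enumerate}[{\rm (1)}]
\item For Ext, linearity always holds.
\item For Tor, it holds when the high Tor modules have dimension at most one.
\item In characteristic $2$ and codimension three, there are modules for which $\reg(\Tor_n^A(M,N))/n$ oscillates between $2$ and $3$.
\end{enumerate}
These results do not say whether a linear upper bound holds for Tor, what happens in characteristic zero or in codimension two, or what remains of (1) over other rings. All of this is contained in the following question.

\begin{question}\label{question}
Which functions of $i$ occur as $\reg(\Tor^A_{2i+\ell}(M,N))$ for $i\gg0$, when $A$ is a complete intersection? Which occur for Tor and for Ext when $A$ is an arbitrary standard graded $K$-algebra?
\end{question}

We answer both parts, up to a linear term. Let $\LK$ be the class of functions $\varphi:\NN\to\NN$ such that a Turing machine computes $\varphi(n)$ using $O(\log n)$ tape cells, if it may ask for the ranks of matrices over $K$ whose entries are computable within the same bound. Define $\EK$ in the same way with $O(n)$ cells. The precise statement is Definition~\ref{def:classes}. Functions in $\LK$ are polynomially bounded, and functions in $\EK$ are exponentially bounded.

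\begin{headtheorem}[Theorems~\ref{thm:upper} and \ref{thm:ci}]\label{thm:A}
Let $K$ be a field, $\ell\in\{0,1\}$ and $\varphi:\NN\to\NN$. The following are equivalent.
\begin{enumerate}[{\rm (i)}]
\item There are a graded complete intersection $A$ over $K$, finitely generated graded $A$-modules $M,N$ and integers $a,b$ such that
\[
\reg\big(\Tor^A_{2i+\ell}(M,N)\big)=\varphi(i)+ai+b\quad\text{for all } i\gg0 .
\]
\item Statement {\rm (i)} holds with $A=K[X_1,\dots,X_d,Y,Z]/(Y^2,Z^2)$ for some $d$, and $N=A/(Y,Z)$.
\item $\varphi\in\LK$.
\end{enumerate}
If these conditions hold and $\varphi(i)/i\to\infty$, one can take $a=b=0$ in {\rm (ii)}.
\end{headtheorem}

Codimension two is the least possible, since Tor over a hypersurface is eventually periodic up to a twist \cite{Eis80}. Outside complete intersections, the difference between Ext and Tor disappears.

\begin{headtheorem}[Theorems~\ref{thm:upper} and \ref{thm:koszul}]\label{thm:B}
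For $K$, $\ell$ and $\varphi$ as above, the following are equivalent.
\begin{enumerate}[{\rm (i)}]
\item There are a standard graded $K$-algebra $A$, finitely generated graded $A$-modules $M,N$ and integers $a,b$ such that $\reg(\Tor^A_{2i+\ell}(M,N))=\varphi(i)+ai+b$ for all $i\gg0$.
\item Statement {\rm (i)} holds with $\Ext_A^{2i+\ell}$ in place of $\Tor^A_{2i+\ell}$.
\item $\varphi\in\EK$.
\end{enumerate}
If these conditions hold, $A$ can be taken to be a Cohen--Macaulay Koszul algebra of dimension two, with $(a,b)=(2,0)$ in {\rm (i)} and $(a,b)=(0,0)$ in {\rm (ii)}.
\end{headtheorem}

Like the question of Ghosh and Puthenpurakal, these theorems concern one parity at a time. For functions that increase fast enough, our constructions prescribe all high degrees at once.

\begin{headexample}[Example~\ref{ex:ci}]
Over every field there are modules over a complete intersection of codimension two such that $\reg(\Tor_n^A(M,N))$ is the $n$th prime for all $n\gg0$. The same is true for $\lfloor n^\alpha\rfloor$, where $\alpha>1$ is any rational number.
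\end{headexample}

\begin{headexample}[Example~\ref{ex:koszul}]
Over every field there are modules over a Koszul algebra of dimension two such that $\reg(\Ext^n_A(M,N))=2^n$ for all $n\gg0$.
\end{headexample}

We also show that no algorithm decides whether the regularity of Tor is eventually linear, even in codimension two (Corollary~\ref{cor:undecidable}).

The proofs rest on the fact that a bidiagonal $(\lambda-1)\times\lambda$ matrix of linear forms in two variables can have a cokernel of regularity $\lambda-2$. We make a fixed pair of modules carry out a computation which produces, in homological degree $n$, one such block of a prescribed size. Much of the work is to show that the configurations not belonging to the intended computation do not affect the regularity.

Several ingredients have earlier sources. The encoding of counter machines by binomial relations is due to Mayr and Meyer \cite{MM82}. The use of linear systems as switches comes from span programs \cite{KW93} and from \cite{ABO99}. Undecidability for Hilbert and Poincar\'e series goes back to Anick \cite{Ani85}. Our modules over $K[Y,Z]/(Y^2,Z^2)$ have the same two-step shape as the first example of \cite{CGN22}. We make no attempt to minimize the number of variables.

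\section{Computability of regularity of Tor and Ext}\label{sec:upper}

\begin{para}[\bf Conventions]\label{conventions}
Throughout, $K$ is an arbitrary field, modules are finitely generated and graded, and maps are homogeneous of degree zero. A graded complete intersection is the quotient of a standard graded polynomial ring over $K$ by a homogeneous regular sequence.

Regularity is defined by local cohomology at the irrelevant ideal. It can therefore be computed over any standard graded subalgebra over which the module is finite. For an exact sequence $0\to L'\to L\to L''\to0$ one has $\reg L'\le\max\{\reg L,\reg L''+1\}$, and $\reg L'=\reg L''+1$ if $\reg L''>\reg L$.
\end{para}

\begin{definition}\label{def:classes}
Fix a \emph{scale} $\nu$, which is either $\nu=n$ or $\nu=2^n$. An \emph{index} is an integer in $[0,\nu^k)$ for a fixed $k$; tuples of indices of fixed length are again regarded as indices. A function of $n$ and of some indices is computed in \emph{small space} if a deterministic Turing machine computes it from their binary expansions using $O(\log\nu)$ cells, including input and output.

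A \emph{uniform family} consists of $\nu^k\times\nu^k$ matrices $\Theta(n,w)$, depending on $n$ and an index $w$. Their entries lie in a fixed finite subset of $K$, and the $(r,s)$ entry is computed from $(n,w,r,s)$ in small space. A function of $n$ is \emph{$K$-computable at scale $\nu$} if it is computed in small space by a machine that may ask for $\rank\Theta(n,w)$, for a fixed uniform family and indices $w$ of its choice.

We write $\LK$ and $\EK$ for the classes of functions $\NN\to\NN$ that are $K$-computable at the scales $n$ and $2^n$ respectively.
\end{definition}

Rectangular matrices are padded with zeros, and finitely many uniform families can be merged into one. Both classes are unaffected by changing finitely many values. They are also stable under the substitutions $n\mapsto 2n+\ell$ and $n\mapsto\lfloor n/2\rfloor$, and under adding linear functions as long as the values remain in $\NN$.

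\begin{theorem}\label{thm:upper}
Let $M$ and $N$ be modules over a standard graded $K$-algebra $A$. The functions $\reg(\Tor^A_n(M,N))$ and $\reg(\Ext^n_A(M,N))$, with values in $\mathbb{Z}\cup\{-\infty\}$, are $K$-computable at scale $2^n$. If $A$ is a complete intersection, they are $K$-computable at scale $n$.
\end{theorem}

Write $A$ as a quotient of $Q=K[X_1,\dots,X_d]$, by a regular sequence if $A$ is a complete intersection. Take $\nu=n$ in that case and $\nu=2^n$ otherwise. The proof needs the following description of a resolution.

\begin{lemma}\label{lem:resolution}
There are maps $\partial_n:G_n\to G_{n-1}$ of graded free $Q$-modules such that $A\otimes_QG_\bullet$ is a free resolution of $M$, with the following properties. The rank of $G_n$ is $\nu^{O(1)}$, and its basis elements have degrees of absolute value $O(n)$. The entries of the $\partial_n$ belong to a fixed finite list of forms. The degrees and the entries are computed in small space.
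\end{lemma}

\begin{proof}
Suppose $A$ is a complete intersection of codimension $c$. We use the construction of Shamash and Eisenbud \cite[\S7]{Eis80}. Its input is a finite $Q$-free resolution $D$ of $M$ and a system of higher homotopies $\sigma_\beta$, $\beta\in\NN^c$, of which finitely many are nonzero. The module $G_n$ is the sum of the $y^{(\beta)}D_j$ with $2|\beta|+j=n$. The component of $\partial$ from $y^{(\beta)}D$ to $y^{(\beta')}D$ is $\sigma_{\beta-\beta'}$, or zero if $\beta-\beta'\notin\NN^c$. The assertions follow.

In general, choose a DG algebra resolution $C$ of $A$ over $Q$ with $C_0=Q$, and a resolution $D$ of $M$ by a DG $C$-module. Truncating at sufficiently high syzygies, we may take both to be free of finite total rank over $Q$. The bar construction of Iyengar \cite{Iye97} (see also \cite[\S\S2.1, 2.2 and 3.1]{Avr98}) gives $G_n$. Its basis consists of the words $[c_1|\cdots|c_p]g$, where the $c_j$ are basis elements of $C_{\ge1}$, $g$ is a basis element of $D$, and $\sum(|c_j|+1)+|g|=n$.

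Each term of $\partial$ differentiates one letter or multiplies two adjacent letters. Distinct terms produce distinct sequences of homological degrees. Hence each nonzero entry is, up to sign, an entry of one of the differentials or multiplication tables. A word occupies $O(n)$ cells, and the assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Choose a free presentation $P_1\to P_0\to N\to0$ over $Q$, and set $Y_n:=G_n\otimes P_0$. Then $T_n:=\Tor_n^A(M,N)$ equals $Z_n/B_n$, where
\[
Z_n:=\partial_n^{-1}\big(\Image(G_{n-1}\otimes P_1)\big),\qquad B_n:=\partial_{n+1}(Y_{n+1})+\Image(G_n\otimes P_1).
\]

We first bound the degrees that matter. By \cite[Thm.~3.5]{CFN08}, there is an exponent $\gamma_0$, depending only on $d$, with the following property. If $\omega\ge2$ and a $Q$-module has a presentation with at most $\omega$ generators, with generators and relations in degrees between $0$ and $\omega$, then its regularity is at most $\omega^{\gamma_0}$. As in \cite{CHH11}, we apply this, after a twist by $O(n)$, to the last three modules of the exact sequence
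\[
0\longrightarrow T_n\longrightarrow Y_n/B_n\longrightarrow G_{n-1}\otimes N\longrightarrow Y_{n-1}/B_{n-1}\longrightarrow0 .
\]
We obtain $\gamma$ such that, for $n\gg0$, all graded Betti numbers of $T_n$ over $Q$ lie in degrees $j$ with $|j|\le\nu^\gamma$.

It remains to compute these Betti numbers. Call a family of subspaces uniform if it has the form $\Theta_1(\Ker\Theta_2)$ for uniform families $\Theta_1,\Theta_2$. Its dimension is $\rank\binom{\Theta_1}{\Theta_2}-\rank\Theta_2$. By adding unknowns, one sees that sums of uniform families of subspaces are uniform, as are their images and preimages under uniform families of matrices.

In monomial bases, the components of degree $j$ of the maps above form uniform families, for $|j|\le\nu^{\gamma+1}$. So do the components of the Koszul differential $\delta$ on $\bigwedge K^d\otimes Y_n$. Thus $(Z_n)_j$ and $(B_n)_j$ are uniform, and we can compute $\dim(T_n)_j$. The Koszul differential on $\bigwedge^lK^d\otimes(T_n)_j$ has rank
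\[
\dim\Big(\delta\big({\textstyle\bigwedge^l}K^d\otimes (Z_n)_j\big)+{\textstyle\bigwedge^{l-1}}K^d\otimes(B_n)_{j+1}\Big)-\dim\Big({\textstyle\bigwedge^{l-1}}K^d\otimes(B_n)_{j+1}\Big).
\]
Hence each Betti number is obtained from a bounded number of rank queries. Running through $0\le l\le d$ and $|j|\le\nu^\gamma$ gives $\reg T_n$. For Ext, replace $G_n$ by its dual and $\partial_n$ by its transpose.
\end{proof}

\section{Pencils with prescribed regularity}\label{sec:pencils}

\begin{para}[\bf Two Kronecker blocks]\label{blocks}
Set $R:=K[u,v]$. The \emph{pencil} of a finite family of pairs $(x_t,x'_t)_{t\in J}$ in a vector space $E$ is the map $R(-1)^J\to E\otimes R$ that sends the $t$th basis element to $ux_t-vx'_t$. For $\lambda\ge2$ we consider two types of families.
\begin{enumerate}[{\rm (I)}]
\item The pairs $(\varepsilon_t,\varepsilon_{t-1})$ for $1\le t\le\lambda$, where $\varepsilon_1,\dots,\varepsilon_{\lambda-1}$ are linearly independent and $\varepsilon_0=\varepsilon_\lambda=0$.
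\item The pairs $(\varepsilon_t,\varepsilon_{t-1})$ for $1\le t\le\lambda-1$, where $\varepsilon_0,\dots,\varepsilon_{\lambda-1}$ are linearly independent.
\end{enumerate}
When $E$ is the span of the $\varepsilon_t$, denote the pencils by $\Delta_\lambda$ and $\Delta'_\lambda$. The first fits into the minimal resolution
\[
0\longrightarrow R(-\lambda)\longrightarrow R(-1)^\lambda\xrightarrow{\ \Delta_\lambda\ }R^{\lambda-1},
\]
where the map on the left has entries $v^{\lambda-1},uv^{\lambda-2},\dots,u^{\lambda-1}$. So $\reg\Ker\Delta_\lambda=\lambda$ and $\reg\Coker\Delta_\lambda=\lambda-2$. The map $\Delta'_\lambda$ is injective with cokernel of regularity $0$. Its dual is the twist $\Delta_\lambda(1)$, after reversing the order of the bases.
\end{para}

The next proposition replaces rank queries by linear relations with at most three terms.

\begin{proposition}\label{prop:normal}
Let $\lambda=\lambda(n)\ge2$ be $K$-computable at scale $\nu$, and choose one of the types {\rm (I)}, {\rm (II)}. There are an integer $k\ge2$, a finite set $\Lambda\subseteq K$ and maps
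\[
t\longmapsto(\mu_j(t),r_j(t))\in\Lambda\times J\qquad(1\le j\le5,\ t\in J:=[0,\nu^k)),
\]
computed from $(n,t)$ in small space without rank queries, such that the following holds for $n\gg0$. Let $(e_r)$ be the standard basis of $K^J$, set $\xi_j(t):=\mu_j(t)e_{r_j(t)}$, and let
\[
E:=K^J\big/\big\langle\,\xi_1(t)+\xi_2(t)+\xi_3(t):t\in J\,\big\rangle .
\]
Then the pairs $(\xi_4(t),\xi_5(t))$ in $E$ form a family of the chosen type, for $t$ in the range specified in~\ref{blocks}. They are zero for all other $t$.
\end{proposition}

\begin{proof}
Let $E^0$ be a vector space with basis $(\varepsilon_r)$, where $r$ runs through a range of indices containing $[0,\lambda]$. Each member of each desired pair is either zero or one of these basis vectors. A machine with rank queries computes this member in small space from $(n,t,j)$, where $j\in\{4,5\}$.

The rank of a matrix is the number of columns outside the span of the earlier columns. We may therefore assume that all queries ask whether $b\in\Image\Theta$, for a uniform family of pairs $(\Theta,b)$. By linear duality, the answer is negative if and only if the system $\Theta^{\mathsf t}y=0$, $b^{\mathsf t}y=1$ is solvable. Thus each of the two possible answers is expressed by the solvability of a uniform system.

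Adjoin to $E^0$ a generator $[\gamma]$ for each configuration $\gamma$ of the machine within its space bound. Impose the following relations.
\begin{enumerate}[{\rm (a)}]
\item $[\gamma]=[\gamma']$ if an ordinary step leads from $\gamma$ to $\gamma'$.
\item $[\gamma]=x$ if $\gamma$ is halting with output $x\in\{0\}\cup\{\varepsilon_r\}$.
\item Suppose $\gamma$ makes a query. For each of the two answers, let $\gamma'$ be the resulting configuration and $(\Theta,b)$ the system expressing that answer. Adjoin a new copy of the target space of $\Theta$. In it, set the columns of $\Theta$ equal to zero, and impose $b=[\gamma]-[\gamma']$.
\end{enumerate}
If $b\in\Image\Theta$, the effect of (c) on the earlier generators is the relation $[\gamma]=[\gamma']$. Otherwise $b$ is part of a basis of $\Coker\Theta$, and (c) imposes no relation on them.

So the span of the $\varepsilon_r$ and the $[\gamma]$ is presented by (b) and by the relations identifying each configuration with its true successor. Send $[\gamma]$ to the output of the run from $\gamma$, or to zero if that run gives no output within the space bound. This defines a retraction onto $E^0$. Hence the $\varepsilon_r$ remain linearly independent, and the generator of each initial configuration equals the desired output. We take these generators for $\xi_4(t)$ and $\xi_5(t)$.

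There are $\nu^{O(1)}$ generators and relations. Their coefficients lie in a finite set and are computed in small space without queries. Replace each relation $\sum_{r=1}^pc_re_r=0$ by the relations $\sigma_r-\sigma_{r-1}-c_re_r=0$ for $1\le r\le p$, where $\sigma_1,\dots,\sigma_{p-1}$ are new generators and $\sigma_0=\sigma_p=0$. This does not change the quotient. Finally, number the generators and relations by elements of $J$. Unused indices serve as free generators and zero relations.
\end{proof}

In the same way, $J$ can be enlarged by adding free generators and setting $\xi_j=0$ on the new indices. We do so below without further comment.

\section{Regularity of Tor over complete intersections}\label{sec:ci}

\begin{theorem}\label{thm:ci}
Let $\psi\in\LK$. There are an integer $a\ge2$, a ring
\[
A=K[X_1,\dots,X_d,Y,Z]/(Y^2,Z^2)
\]
and an $A$-module $M$ such that, with $N:=A/(Y,Z)$ and $\rho(n):=\psi(n)+an$,
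\[
\reg\big(\Tor_n^A(M,N)\big)=\max\{\rho(n),\,\rho(n-1)+2\}\quad\text{for all }n\gg0 .
\]
If $\psi(n)/n\to\infty$, there are also such $A$ and $M$ with $a=0$.
\end{theorem}

The proof is given after two preparations. The first shows that sums of powers of ideals appear in Tor. The second shows that sums of powers can run a machine.

\begin{proposition}\label{prop:powers}
Let $S$ be a standard graded polynomial ring and $F$ a graded free $S$-module. For $1\le j\le r$, let $h_j\in F$ be homogeneous and let $I_j\subseteq S$ be generated by forms of one degree $\delta_j\ge1$. Set $L_n:=F/\sum_jI_j^nh_j$ and
\[
c(n):=\max\big\{\reg L_n,\ \reg F,\ \reg(S/I_j^p)+\deg h_j\ :\ 1\le j\le r,\ 1\le p<n\big\}.
\]
If $c(n)\to\infty$, there are $A$, $M$, $N$ of the form in Theorem~\ref{thm:ci} and an integer $\theta$ such that
\[
\reg\big(\Tor_n^A(M,N)\big)=\max\{c(n+1)+n+1,\ c(n)+n+2\}+\theta\quad\text{for all }n\gg0 .
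\]
\end{proposition}

\begin{proof}
\emph{Step 1: a pair of maps.} Let $f_{j1},f_{j2},\dots$ be the given generators of $I_j$. Introduce a variable $b_{jl}$ of degree $\delta_j$ for each $f_{jl}$, and set $S'':=S[b_{jl}: j,l]$. Regard $S$ and $S_j:=S[b_{j1},b_{j2},\dots]$ as quotients of $S''$. Define $S''$-modules
\[
W:=F\oplus\bigoplus_j\big(S_js_j\oplus S_js'_j\big),\qquad U:=\bigoplus_j\Big(S_j\tau_j\oplus\bigoplus_lS_j\sigma_{jl}\Big).
\]
Here $s_j,s_j',\tau_j$ have degree $\deg h_j$, and $\sigma_{jl}$ has degree $\deg h_j+\delta_j$. Define $\alpha,\beta:U\to W$ by
\[
\alpha(\sigma_{jl})=f_{jl}s_j,\quad\beta(\sigma_{jl})=-b_{jl}s_j,\qquad\alpha(\tau_j)=s'_j,\quad\beta(\tau_j)=s_j-h_j .
\]
For $w\in W$, let $w^{(p)}$ be its copy in the $p$th summand of $W^n$, with $w^{(0)}=w^{(n+1)}=0$. Set
\[
\Phi_n:U^{n+1}\longrightarrow W^n,\qquad(x_0,\dots,x_n)\longmapsto\sum_{p=0}^n\big(\alpha(x_p)^{(p)}+\beta(x_p)^{(p+1)}\big).
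\]

\emph{Step 2: the cokernel.} The relations coming from $\tau_j$ with $1\le p\le n$ eliminate the generators $(s'_j)^{(p)}$. The one with $p=0$ says that $s_j^{(1)}=h_j^{(1)}$. The relations coming from the $\sigma_{jl}$ define an $S_j$-module $T_j$, with generators $s_j^{(1)},\dots,s_j^{(n)}$ and relations
\[
f_{jl}\,s_j^{(p)}=b_{jl}\,s_j^{(p+1)}\qquad(0\le p\le n).
\]
We claim that, as an $S$-module,
\begin{equation}\label{eq:Tj}
T_j=\bigoplus_{p=1}^n\big(S/I_j^{\,n+1-p}\big)\,s_j^{(p)} .
\end{equation}
Drop the subscript $j$ and use multi-index notation. The relations give $f^\mu s^{(p)}=b^\mu s^{(n+1)}=0$ for $|\mu|=n+1-p$, so the right side maps to $T$. In the other direction, send $b^\mu s^{(p)}$ to $f^\mu s^{(p-|\mu|)}$ if $|\mu|<p$, and to zero otherwise. This $S$-linear map respects all monomial multiples of the relations. For $p=n$ this is because $f_lf^\mu\in I^{|\mu|+1}$, which annihilates the summand generated by $s^{(n-|\mu|)}$. The two maps are inverse to each other, proving \eqref{eq:Tj}.

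Each $b_{jl}$ already annihilates $s_j^{(1)}$ and $h_j^{(1)}$. Identifying these two elements therefore gives an isomorphism of graded $S$-modules
\[
\Coker\Phi_n\cong L_n\oplus F^{n-1}\oplus\bigoplus_j\bigoplus_{p=1}^{n-1}\big(S/I_j^p\big)(-\deg h_j).
\]
For $n\ge2$ this module has regularity $c(n)$.

\emph{Step 3: passage to Tor.} Let $S':=S[w_{jl}:j,l]$ be standard graded, and embed $S''$ in it by $b_{jl}\mapsto w_{jl}^{\delta_j}$. Then $S'$ is free over $S''$, with a monomial basis of top degree $\theta:=\sum_{j,l}(\delta_j-1)$. Extend $U,W,\alpha,\beta,\Phi_n$ to $S'$, keeping the notation. The new cokernel is a finite direct sum of twists of the old one over $S$, so $\reg\Coker\Phi_n=c(n)+\theta$. This tends to infinity while $U$ and $W$ are fixed. By~\ref{conventions}, $\reg\Ker\Phi_n=c(n)+\theta+2$ for $n\gg0$.

Set $A:=S'[Y,Z]/(Y^2,Z^2)$ and $M:=U\oplus W(-1)$, where $Y$ and $Z$ act by $\alpha$ and $\beta$ on $U$ and by zero on $W$. The module $N=A/(Y,Z)$ is resolved by the tensor product of the periodic complexes on $Y$ and on $Z$. This resolution has basis elements $g_{p,q}$ of homological and internal degree $p+q$, with
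\[
\partial g_{p,q}=Yg_{p-1,q}+(-1)^pZg_{p,q-1}.
\]
After tensoring with $M$, the only nonzero component of the $n$th differential goes from $U^{n+1}(-n)$ to $W^n(-n)$. It becomes $\Phi_n(-n)$ after changing the signs of some summands in its source and target. Hence
\[
\Tor_n^A(M,N)\cong(\Ker\Phi_n)(-n)\oplus(\Coker\Phi_{n+1})(-n-1),
\]
and the formula follows.
\end{proof}

\begin{para}[\bf Counter machines]\label{counters}
A counter machine has finitely many states and $m$ counters $c=(c_1,\dots,c_m)\in\Omega:=\{0,\dots,n\}^m$. Each non-halting state $q$ carries one instruction, of one of two kinds:
\begin{itemize}
\item[$(-)$] if $c_i=0$ go to $q'$; otherwise decrease $c_i$ by one and go to $q''$;
\item[$(+)$] if $c_i=n$ go to $q'$; otherwise increase $c_i$ by one and go to $q''$.
\end{itemize}
For $n\gg0$ such machines simulate Turing machines using $O(\log n)$ cells; see \cite{FMR68}. Indeed, the tape is stored in a bounded number of counters, each holding $\lfloor\log_2n\rfloor$ bits. Copying, doubling and halving are performed by loops, and $n$ itself is obtained by repeating $(+)$.
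\end{para}

\begin{setup}\label{setup:ci}
Apply Proposition~\ref{prop:normal} at scale $n$, with type (I), to a function $\lambda\ge2$ in $\LK$. For $m\ge k$, identify an index with its vector of digits in base $n+1$, least significant digit first. Thus we may take $J=\{c\in\Omega:c_i=0\text{ for }i>k\}$.

By~\ref{counters}, there is a counter machine with states $q_1,\dots,q_5$ and halting states $q^\mu$ ($\mu\in\Lambda$) with the following property: for $n\gg0$ and $t\in J$, the run from $(q_j,t)$ ends at $(q^{\mu_j(t)},r_j(t))$. Let $m$ be its number of counters.

Set $S:=R[x_1,\bar x_1,\dots,x_m,\bar x_m]$. Let $F$ be the free $S$-module on the states and one further symbol $g$, all in degree zero. For such a basis element $q$ and $c\in\Omega$, write
\[
[q,c]:=\prod_{i=1}^mx_i^{c_i}\bar x_i^{\,n-c_i}\cdot q .
\]
Let $P_n$ be the quotient of $F$ by $\sum_i(x_i,\bar x_i)^{n+1}F$ and by the following elements:
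\begin{itemize}
\item[(R1)] $[q,c]-[q',c']$, whenever one step leads from $(q,c)$ to $(q',c')$;
\item[(R2)] $[q^\mu,c]-\mu[g,c]$, for $c\in\Omega$ and $\mu\in\Lambda$;
\item[(R3)] $[q_1,t]+[q_2,t]+[q_3,t]$, for $t\in J$;
\item[(R4)] $u[q_4,t]-v[q_5,t]$, for $t\in J$.
\end{itemize}
For a fixed integer $\kappa\ge1$, let $P_n^\kappa$ be the quotient of $P_n$ by
\begin{itemize}
\item[(R5)] $[q_4,t_0]$, where $t_0:=\kappa(n+1)$ has digits $(0,\kappa,0,\dots,0)$.
\end{itemize}
\end{setup}

\begin{lemma}\label{lem:shape}
With Setup~\ref{setup:ci}, there are an integer $e$ and finitely many pairs $(I_j,h_j)$ as in Proposition~\ref{prop:powers}, independent of $n$, such that $P_n=L_{n-e}$ for $n\gg0$. Moreover, $\reg(S/I_j^p)<mp$ for all $p\ge1$. The same holds for $P_n^\kappa$.
\end{lemma}

\begin{proof}
Write $\mathfrak p_i:=(x_i,\bar x_i)$. The elements (R1)--(R5) fall into finitely many families, each generating a submodule $\prod_iJ_i^{\,n-e_i}\cdot h$. Here $J_i$ is one of $(x_i)$, $(\bar x_i)$, $\mathfrak p_i$, and the homogeneous element $h$ and the integers $e_i\ge0$ do not depend on $n$. Explicitly, an instruction $(-)$ on the first counter gives
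\[
\bar x_1^{\,n}\prod_{i\ne1}\mathfrak p_i^n\cdot(q-q')\qquad\text{and}\qquad\mathfrak p_1^{n-1}\prod_{i\ne1}\mathfrak p_i^n\cdot(x_1q-\bar x_1q''),
\]
and $(+)$ is symmetric. For (R2) the ideal is $\prod_i\mathfrak p_i^n$. For (R3) and (R4) it is $\prod_{i\le k}\mathfrak p_i^n\prod_{i>k}\bar x_i^{\,n}$. The element (R5) is $\bar x_2^{\,n-\kappa}\prod_{i\ne2}\bar x_i^{\,n}\cdot x_2^\kappa q_4$.

Choose $e$ at least as large as all the $e_i$. Then
\[
\prod_iJ_i^{\,n-e_i}\cdot h=\Big(\prod_iJ_i\Big)^{n-e}\cdot\Big(\prod_iJ_i^{\,e-e_i}h\Big),\qquad\mathfrak p_i^{n+1}F=\mathfrak p_i^{n-e}\cdot\mathfrak p_i^{e+1}F .
\]
We take for the $h_j$ homogeneous generators of the second factors. Each $I_j^p$ is a product of powers of linear ideals in disjoint sets of variables. So it has a linear resolution, and it is generated in degree at most $mp$.
\end{proof}

\begin{lemma}\label{lem:regP}
With Setup~\ref{setup:ci}, $\reg P_n=mn+\lambda(n)-2$ for $n\gg0$. If moreover $\lambda(n)\ge2t_0$, then $\reg P_n^\kappa=mn+\lambda(n)-t_0-2$.
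\end{lemma}

\begin{proof}
Grade $F$ by $\NN^m$, giving $x_i$ and $\bar x_i$ the $i$th unit vector as degree, and $R$ degree zero. Only multidegrees in $\Omega$ survive in $P_n$. So $P_n$ is finite over $R$, and we compute its regularity over $R$.

All the elements (R1)--(R5) have multidegree $(n,\dots,n)$. The other components are therefore free over $R$, generated in degrees less than $mn$. Let $V$ be the $K$-vector space on the symbols $[q,c]$ modulo (R1)--(R3). The component of $P_n$ in multidegree $(n,\dots,n)$ is the cokernel of the pencil of the pairs $([q_4,t],[q_5,t])$ in $V$, twisted by $-mn$.

Define $\iota:K^J\to V$ by $\iota(e_r)=[g,r]$. Following the run from $(q_j,t)$ gives $[q_j,t]=\iota(\xi_j(t))$ for $t\in J$. By (R3), $\iota$ factors through the space $E$ of Proposition~\ref{prop:normal}.

To see that $\iota$ is injective on $E$, define $\pi:V\to E$ as follows. Set $\pi[g,c]=e_c$ if $c\in J$, and $\pi[g,c]=0$ otherwise. If the run from $(q,c)$ ends at $(q^\mu,c')$, set $\pi[q,c]=\mu\,\pi[g,c']$. If it never halts, set $\pi[q,c]=0$. This respects (R1) and (R2), because the machine is deterministic. It sends (R3) to the defining relations of $E$. So $\pi$ is well defined, and $\pi\iota$ is the identity.

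Thus the pencil is the direct sum of $\Delta_\lambda$ and a zero map, and~\ref{blocks} gives the first formula. The relation (R5) sets $\varepsilon_{t_0}=0$. This replaces $\Delta_\lambda$ by $\Delta_{t_0}\oplus\Delta_{\lambda-t_0}$, which gives the second formula.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ci}]
Use Setup~\ref{setup:ci} with $\lambda(n):=\psi(n)+n+2$. For the first assertion, take the modules $P_n$ and $a:=m+2$. For the second, take $P_n^\kappa$ with $\kappa:=m+2$, and $a:=0$. By Lemma~\ref{lem:regP}, for $n\gg0$ the regularities are respectively
\[
\psi(n)+(m+1)n\qquad\text{and}\qquad\psi(n)-n-\kappa .
\]
In either case the regularity equals $\rho(n)-n$ up to an additive constant, and its difference with $mn$ tends to infinity.

Apply Proposition~\ref{prop:powers} to the data of Lemma~\ref{lem:shape}. The terms other than $\reg L_{n-e}$ in the definition of $c(n-e)$ are at most $mn+O(1)$. Hence $c(n-e)=\reg L_{n-e}$ for $n\gg0$, and there is a constant $C$ such that
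\begin{equation}\label{eq:shifted}
\reg\big(\Tor^A_{n-e-1}(M,N)\big)=\max\{\rho(n),\,\rho(n-1)+2\}+C\quad\text{for all }n\gg0 .
\end{equation}
For large $s$, the $s$th syzygy of $M$ is maximal Cohen--Macaulay. Since $A$ is Gorenstein, it is also an $(s+e+1)$st syzygy of a graded module $M'$. Then $\Tor_n^A(M',N)\cong\Tor_{n-e-1}^A(M,N)$ for $n\gg0$, and $M'(C)$ is the required module.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The implication (ii)$\Rightarrow$(i) is trivial, and (i)$\Rightarrow$(iii) follows from Theorem~\ref{thm:upper}. Assume (iii). Apply Theorem~\ref{thm:ci} to the function given by $\psi(2i+\ell)=\varphi(i)+2$ and $\psi(2i+\ell-1)=\varphi(i)$. For $n=2i+\ell$ we have $\rho(n)\ge\rho(n-1)+2$. So the regularity of $\Tor_n^A(M,N)$ is $\varphi(i)+2ai$ plus a constant, which a twist of $M$ removes. If $\varphi(i)/i\to\infty$, we may take $a=0$.
\end{proof}

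\begin{remark}
Lemmas~\ref{lem:shape} and \ref{lem:regP} also concern powers of ideals. Up to a linear term and a shift of $n$, every function in $\LK$ is the regularity of $F/\sum_jI_j^nh_j$ for suitable monomial ideals $I_j$. This may be compared with the quadratic example for a sum of two powers in \cite{HT26}.
\end{remark}

\section{Regularity of Ext and Tor over Koszul algebras}\label{sec:koszul}

For a finite set $\Gamma$, let
\[
A_\Gamma:=R[y_a,z_a:a\in\Gamma]\big/\big((y_a:a\in\Gamma)^2+(z_a:a\in\Gamma)^2\big).
\]
This ring is finite and free over $R=K[u,v]$, so it is Cohen--Macaulay of dimension two. It is Koszul, being defined by quadratic monomials. We regard $R$ as a quotient of $A_\Gamma$.

\begin{theorem}\label{thm:koszul}
Let $\rho\in\EK$.
\begin{enumerate}[{\rm (i)}]
\item For some $\Gamma$ there is a module $M$ over $A=A_\Gamma$ such that
\[
\reg\big(\Ext_A^n(R,M)\big)=\max\{\rho(n),\,\rho(n-1)-2\}\quad\text{for all }n\gg0 .
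\]
\item For some $\Gamma$ there is a module $M$ over $A=A_\Gamma$ such that
\[
\reg\big(\Tor^A_n(M,R)\big)=n+\max\{\rho(n),\,\rho(n-1)+1\}\quad\text{for all }n\gg0 .
\]
\end{enumerate}
\end{theorem}

Here the basis of the resolution of $R$ plays the role of the tape. We describe the machine before giving the proof.

\begin{para}[\bf Tape machines]\label{tape}
Let $X_n$ be the set of pairs $(w,w')$ of words in $\Gamma$ of total length $n$. We view such a pair as a tape of $n$ cells containing the reverse of $w$ followed by $w'$, with the head between the two words.

Each non-halting state of a tape machine reads one of the two words. A step removes the first letter of that word. Depending on the state and on this letter, it then puts one letter in front of one of the two words and changes the state. The machine stops if the word to be read is empty or if no instruction applies. This is a one-tape Turing machine confined to $n$ cells. By the usual enlargement of the alphabet, it can simulate any given machine that uses $O(n)$ cells.
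\end{para}

\begin{setup}\label{setup:koszul}
Apply Proposition~\ref{prop:normal} at scale $2^n$, with either type, to a function $\lambda\ge2$ in $\EK$. Let $\Gamma$ contain two markers $\lm,\rmk$ and a set $D$ of $2^{k+1}$ digits. For $n\gg0$ we may take $J=D^{n-2}$. For $t\in J$ write $\langle t\rangle:=(\lm,\,t\rmk)\in X_n$.

For $\Gamma$ large enough, there is a tape machine with states $q'_1,\dots,q'_5$ and halting states $q^\mu$ ($\mu\in\Lambda$) whose run from $(q'_j,\langle t\rangle)$ ends at $(q^{\mu_j(t)},\langle r_j(t)\rangle)$. We choose it so that no instruction alters a marker or writes a marker over another letter.

For each $j$ we add four new states, which perform a preliminary pass without changing the tape.
\begin{itemize}
\item The state $q_j$ moves digits from $w'$ to $w$. On reading $\rmk$, it moves it to $w$ and enters $p_j^+$.
\item The state $p_j^+$ moves $\rmk$ back to $w'$ and enters $p_j$.
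\item The state $p_j$ moves digits from $w$ to $w'$. On reading $\lm$, it moves it to $w'$ and enters $p_j^-$.
\item The state $p_j^-$ moves $\lm$ back to $w$ and enters $q'_j$.
\end{itemize}
These states have no other instructions.

Let $W$ be the free $R$-module on the states and one further symbol $g$, all in degree zero. Write $[q,w,w']$ for the basis elements of $W^{X_n}$. For each $(w,w')\in X_{n-1}$ consider the following elements:
\begin{itemize}
\item[(T1)] for each instruction, the difference of the two configurations it relates; for instance $[q,aw,w']-[q',w,a'w']$, if $q$ reads $a$ from the first word and puts $a'$ on the second;
\item[(T2)] $[q^\mu,\lm w,w']-\mu[g,\lm w,w']$, for $\mu\in\Lambda$;
\item[(T3)] $[q_1,\lm w,w']+[q_2,\lm w,w']+[q_3,\lm w,w']$;
\item[(T4)] $u[q_4,\lm w,w']-v[q_5,\lm w,w']$;
\item[(T5)] $[p_j^+,w,aw']$ and $[p_j^-,aw,w']$, for $a\in\Gamma$ and $1\le j\le5$.
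\end{itemize}
Let $U$ be the free $R$-module with one generator for each of these finitely many rules, of degree one for (T4) and degree zero otherwise. The rules define a map $\Psi_n:U^{X_{n-1}}\to W^{X_n}$. Every term adds exactly one letter to $(w,w')$. Hence there are maps $\alpha_a,\beta_a:U\to W$, independent of $n$, such that
\begin{equation}\label{eq:Psi}
\Psi_n\big(x\cdot(w,w')\big)=\sum_{a\in\Gamma}\big(\alpha_a(x)\cdot(aw,w')+\beta_a(x)\cdot(w,aw')\big)\qquad(x\in U).
\end{equation}
\end{setup}

\begin{lemma}\label{lem:decomposition}
With Setup~\ref{setup:koszul}, for $n\gg0$ the map $\Psi_n$ is a direct sum of an identity map, a zero map, copies of $\Delta'_2$, and one copy of $\Delta_{\lambda(n)}$ in type {\rm (I)} or of $\Delta'_{\lambda(n)}$ in type {\rm (II)}.
\end{lemma}

\begin{proof}
Let $V$ be the vector space on the symbols $[q,w,w']$ modulo all the rules except (T4). These rules have constant coefficients. After homogeneous changes of bases, $\Psi_n$ is therefore the direct sum of an identity map, a zero map, and the pencil of the pairs $([q_4,s],[q_5,s])$ in $V$. Here $s$ runs through the elements $(\lm w,w')$ of $X_n$. We divide these into three kinds.
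\begin{itemize}
\item $s$ is \emph{proper} if $s=\langle t\rangle$ for some $t\in J$.
\item $s$ is \emph{long} if $w'=t\rmk w''$ with $t$ a word in $D$, and $w$ or $w''$ is nonempty.
\item $s$ is \emph{open} otherwise.
\end{itemize}

If $s$ is long, the run from $(q_j,s)$ passes through one of the configurations in (T5). So $[q_j,s]=0$ in $V$.

If $s=\langle t\rangle$ is proper, then $[q_j,s]=\iota(\xi_j(t))$, where $\iota(e_r):=[g,\langle r\rangle]$. By (T3), $\iota$ is defined on the space $E$ of Proposition~\ref{prop:normal}.

If $s$ is open, the run from $(q_j,s)$ stops while still in the state $q_j$. Its final configuration determines $s$, since one recovers $s$ by moving the head back to the nearest $\lm$.

Let $E'$ be the vector space with basis $e_{s,j}$, for $s$ open and $j\in\{4,5\}$. Define $\pi:V\to E\oplus E'$ as follows. Send $[g,\langle r\rangle]$ to $e_r$. Send a configuration to $\mu e_r$ if its run ends at $(q^\mu,\langle r\rangle)$. Send it to $e_{s,j}$ if its run ends at the final configuration of the run from $(q_j,s)$, where $s$ is open and $j\in\{4,5\}$. Send all other symbols to zero.

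This respects (T1) and (T2). For the other rules, note that the cells containing markers never change, and that a run which has left the state $q_j$ never returns to any of $q_1,\dots,q_5$. A configuration in (T5) either has no successor, or has $\rmk$ outside the last cell, or has $\lm$ outside the first cell. In each case it is sent to zero. The element (T3) is sent to a defining relation of $E$ if $s$ is proper. If $s$ is long or open, each of its terms is sent to zero. So $\pi$ is well defined.

Now $\pi\iota$ is the inclusion of $E$, and $\pi[q_j,s]=e_{s,j}$ for $s$ open and $j\in\{4,5\}$. Thus $\iota$ is injective, and these elements $[q_j,s]$ are linearly independent modulo $\iota(E)$. The proper $s$ therefore contribute the block of the chosen type and zero columns. Each open $s$ contributes a copy of $\Delta'_2$, and each long $s$ contributes a zero column.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:koszul}]
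The minimal resolution $\mathbb G$ of $R$ over $A=A_\Gamma$ is the tensor product of the resolutions for the $y_a$ and for the $z_a$. Its $n$th module has basis $X_n$ in degree $n$. The differential is
\[
(aw,a'w')\longmapsto y_a\cdot(w,a'w')+(-1)^{|w|+1}z_{a'}\cdot(aw,w'),
\]
where a term is omitted when the corresponding word is empty.

(i) Use Setup~\ref{setup:koszul} with type (I) and $\lambda(n):=\rho(n-1)+n-1$ for $n\ge3$. Let $M:=U\oplus W(-1)$, where $y_a$ and $z_a$ act by $\alpha_a$ and $\beta_a$ on $U$ and by zero on $W$. In $\Hom_A(\mathbb G,M)$, the only nonzero component of the differential into cohomological degree $n$ is the map \eqref{eq:Psi}, twisted by $n-1$, with signs depending on $|w|$. These signs are removed by rescaling the source and the target according to the length of the first word. Therefore
\[
\Ext_A^n(R,M)\cong(\Ker\Psi_{n+1})(n)\oplus(\Coker\Psi_n)(n-1).
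\]
By Lemma~\ref{lem:decomposition} and~\ref{blocks}, $\reg\Ker\Psi_n=\lambda(n)$ and $\reg\Coker\Psi_n=\lambda(n)-2$. Indeed, the other summands contribute at most $1$ and $0$ respectively. So the regularity of $\Ext_A^n(R,M)$ is $\max\{\lambda(n+1)-n,\ \lambda(n)-n-1\}$, as claimed.

(ii) Use type (II) and $\lambda(n):=\rho(n-1)+3$. Write $(-)^*=\Hom_R(-,R)$, and let $M':=W^*\oplus U^*(-1)$, where $y_a$ and $z_a$ act by $\alpha_a^*$ and $\beta_a^*$. As in (i), the complex $M'\otimes_A\mathbb G$ gives
\[
\Tor_n^A(M',R)\cong(\Ker\Psi_n^*)(-n)\oplus(\Coker\Psi_{n+1}^*)(-n-1).
\]
By Lemma~\ref{lem:decomposition}, $\Psi_n^*$ is the direct sum of an identity map, a zero map, copies of $\Delta_2(1)$, and $\Delta_{\lambda(n)}(1)$. Since $\lambda(n)\ge3$, its kernel has regularity $\lambda(n)-1$ and its cokernel has regularity $\lambda(n)-3$. So the regularity of $\Tor_n^A(M',R)$ is $n+\max\{\rho(n-1)+2,\ \rho(n)+1\}$. We take $M:=M'(1)$.
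\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
By Theorem~\ref{thm:upper}, each of (i) and (ii) implies (iii). Assume (iii). Define $\rho(2i+\ell):=\varphi(i)+1$, and $\rho(n):=0$ for $n$ of the other parity. Theorem~\ref{thm:koszul} gives regularity $\varphi(i)+1$ for Ext and $\varphi(i)+2i+\ell+1$ for Tor in homological degree $2i+\ell$. Twisting $M$ removes the constants.
\end{proof}

\section{Examples on growth of regularity}\label{sec:examples}

None of the functions in this section needs rank queries, so the examples exist over every field.

\begin{example}\label{ex:ci}
Suppose $\psi\in\LK$ satisfies $\psi(n)/n\to\infty$ and $\psi(n)\ge\psi(n-1)+2$ for $n\gg0$. Theorem~\ref{thm:ci} gives modules over a complete intersection of codimension two with
\[
\reg\big(\Tor_n^A(M,N)\big)=\psi(n)\quad\text{for all }n\gg0 .
\]
This applies to $\lfloor n^\alpha\rfloor$ for every rational $\alpha>1$. It also applies to the $n$th prime, which is $O(n^2)$ and is found by trial division in space $O(\log n)$. So there is no linear bound for the regularity of Tor, and no polynomial bound of a degree depending only on the codimension. On the other hand, by Theorem~\ref{thm:upper} each pair of modules over a complete intersection satisfies some polynomial bound.
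\end{example}

\begin{example}
For $\psi(n)=\lfloor n\sqrt2\rfloor$, the first assertion of Theorem~\ref{thm:ci} gives modules for which $\reg(\Tor_n^A(M,N))/n$ converges to an irrational number.

For $\psi(n)=2^{\lfloor\log_2n\rfloor}$, it gives modules for which this ratio has lower limit $a+\frac12$ and upper limit $a+1$, along each parity. Thus oscillation of the kind found in \cite{CGN22} also occurs in characteristic zero and in codimension two.
\end{example}

\begin{example}\label{ex:koszul}
If $\rho\in\EK$ is nondecreasing, Theorem~\ref{thm:koszul}(i) gives $\reg(\Ext^n_A(R,M))=\rho(n)$ for all $n\gg0$. The choices $\rho(n)=2^n$ and $\rho(n)=2^{\lfloor\sqrt n\rfloor}$ yield exponential and intermediate growth over Koszul algebras of dimension two.
\end{example}

\begin{corollary}\label{cor:undecidable}
Fix a field $K$. Consider modules $M$ over $A=K[X_1,\dots,X_d,Y,Z]/(Y^2,Z^2)$, with $d$ variable, given by presentations with coefficients in the prime field. Set $N:=A/(Y,Z)$. No algorithm decides whether $\reg(\Tor_{2i}^A(M,N))$ is eventually linear in $i$. No algorithm decides whether it is bounded above by a linear function.
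\end{corollary}

\begin{proof}
Let $\mathcal T$ be a Turing machine. Set $\psi(n):=n^2$ if $\mathcal T$ halts on the empty input within $\lfloor\log_2n\rfloor$ steps, and $\psi(n):=0$ otherwise. From $\mathcal T$ one can write down a machine computing $\psi$ without rank queries, together with a bound $O(\log n)$ for its space.

The constructions of Proposition~\ref{prop:normal}, Setup~\ref{setup:ci}, Lemma~\ref{lem:shape} and Proposition~\ref{prop:powers} are algorithmic, and in this case they use only integer coefficients. They produce a presentation of a module $M$ satisfying \eqref{eq:shifted}, with $\rho(n)=\psi(n)+an$ and $a\ge2$. If $\mathcal T$ never halts, the regularity of $\Tor_n^A(M,N)$ is eventually linear in $n$. If $\mathcal T$ halts, it is $n^2+O(n)$. Either algorithm would therefore solve the halting problem.
\end{proof}

\end{document}
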